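\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\qbinom}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\newcommand{\te}{\widetilde{e}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\oL}{\overline{L}}
\newcommand{\Weyl}{\mathsf{W}_0}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
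\numberwithin{equation}{section}

\begin{document}
\title[Existence of KR crystals for all nodes]{Existence of Kirillov--Reshetikhin crystals for all nodes:\\ a uniform proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kirillov--Reshetikhin module $W^{r,s}$ has a crystal pseudobase, by one argument that applies to all affine types and does not use the classical decomposition.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\g$ be an affine Kac--Moody algebra with underlying simple Lie algebra $\g_0$. The Kirillov--Reshetikhin (KR) modules $W^{r,s}$ are finite-dimensional simple $U_q'(\g)$-modules indexed by a node $r$ of $\g_0$ and a positive integer $s$. They are obtained by fusing $s$ copies of a fundamental module~\cite{KKMMNN92,Kashiwara02}. Their $q$-characters solve the $T$-system~\cite{Nakajima03,Hernandez06,Hernandez10}, which compares $W^{r,s+1} \otimes W^{r,s-1}$ with a tensor product of two shifted copies of $W^{r,s}$.

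Hatayama \textit{et al.}~\cite{HKOTY99,HKOTT02} conjectured that each $W^{r,s}$ gives rise to a crystal, the KR crystal $B^{r,s}$. The case $s = 1$ is due to Kashiwara~\cite{Kashiwara02}. For general $s$, Kang \textit{et al.}~\cite{KKMMNN92} gave a criterion for the existence of a crystal pseudobase and checked it for the nodes adjacent or conjugate to $0$. It was later checked in the nonexceptional types~\cite{Okado07,OS08} and in types $G_2^{(1)}$ and $D_4^{(3)}$~\cite{Naoi18}. Biswal and Scrimshaw~\cite{BS20} completed the list of nodes with a multiplicity free classical decomposition, and Naoi and Scrimshaw~\cite{NS21} treated the near adjoint nodes. To apply the criterion, one needs the classical decomposition, an explicit vector for each summand, and estimates on norms attached to these vectors. This is done one family of nodes at a time. A uniform proof is listed as an open problem in~\cite{JS26}, where a uniform model is given for the nodes conjugate to $0$.

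We give a proof of the theorem of~\cite{BS20} that needs none of these data and has no cases. It never uses multiplicity freeness, so it shows that $W^{r,s}$ has a crystal pseudobase for all $\g$, $r$, and $s$. There are two steps. First, the natural bilinear form on $W^{r,s}$ is positive definite. Indeed, positivity passes from $W^{r,s} \otimes W^{r,s}$ to $W^{r,s+1} \otimes W^{r,s-1}$ when we move the two spectral parameters apart. This gives a crystal lattice, in which the highest weight vector generates a set that is orthonormal up to signs at $q = 0$. Second, this set spans. We see this by taking a trace of the derivative of the $R$-matrix.

The first step adapts the induction through ends of complementary series used for Speh representations of $p$-adic general linear groups, which goes back to Tadi\'c~\cite{Tadic86} (see also~\cite{Badulescu14}). The idea of extracting a pseudobase from a positive definite integral form is from~\cite{K91,KKMMNN92}. The derivative of the $R$-matrix is the usual local Hamiltonian of a spin chain, and it plays the role of the energy function of~\cite{KKMMNN92a}. Besides the tensor product rule, we quote two results: the basic properties of fundamental modules (Proposition~\ref{prop:fundamental}) and the shape of the first two terms of the $q$-character of $W^{r,s}$ (Proposition~\ref{prop:qchar}).

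As a consequence, the crystals that enter the $X = M$ conjecture~\cite{HKOTY99,HKOTT02} exist in every affine type. As in~\cite{BS20}, the crystal $B^{r,s}$ is the quotient of a pseudobase by signs. We do not address whether the signs can be removed, or whether $B^{r,s}$ is perfect.

Section~\ref{sec:background} fixes notation and states the quoted results. Section~\ref{sec:existence} contains the main theorem and its proof.

\section{Background}
\label{sec:background}

Let $(\alpha_i)_{i \in I}$ and $(h_i)_{i \in I}$ be the simple roots and coroots of $\g$. We choose the node $0$ as in~\cite{Kac90}, and $I_0 = I \setminus \{0\}$ is the index set of $\g_0$. Weights are taken modulo the null root, and all weights below have level zero. We write $\varpi_r$ for the level-zero fundamental weights, $\sigma_i$ for the simple reflections, and $\Weyl$ for the Weyl group of $\g_0$. On level-zero weights, $h_0$ agrees with a nonzero multiple of a coroot of $\g_0$, and $\sigma_0$ agrees with the corresponding reflection in $\Weyl$.

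\subsection{Quantum groups}

Let $U = U_q'(\g)$ be the quantum affine algebra over $\QQ(q)$, with generators $e_i$, $f_i$, $q^{\pm h_i}$ for $i \in I$. Put $q_i = q^{d_i}$ and $K_i = q^{d_i h_i}$, where the $d_i$ are the coprime positive integers that symmetrize the Cartan matrix. We use the standard notation for divided powers and symmetric $q$-binomial coefficients. The coproduct $\Delta$ and an anti-involution $\psi$ fixing each $q^{h_i}$ are given by
\begin{align*}
\Delta(e_i) &= e_i \otimes K_i^{-1} + 1 \otimes e_i, & \psi(e_i) &= q_i^{-1} K_i^{-1} f_i, \\
\Delta(f_i) &= f_i \otimes 1 + K_i \otimes f_i, & \psi(f_i) &= q_i^{-1} K_i e_i.
\end{align*}
They satisfy $\Delta \psi = (\psi \otimes \psi) \Delta$. Let
\[
K_{\ZZ} = \{ f/g \mid f \in \ZZ[q,q^{-1}],\ g \in 1 + q\ZZ[q] \},
\]
and let $U_{K_{\ZZ}}$ be the $K_{\ZZ}$-subalgebra of $U$ with the same generators. Nonzero $q_i$-integers are units in $K_{\ZZ}$, so $U_{K_{\ZZ}}$ contains the divided powers.

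Modules are finite-dimensional sums of weight spaces, possibly over an extension field of $\QQ(q)$. For a module $M$ and a nonzero scalar $a$, the module $M_a$ is the same space with $e_0$ and $f_0$ replaced by $a e_0$ and $a^{-1} f_0$. We say that \defn{$q$ is real} when we have embedded $\QQ(q)$ in $\RR$ by sending $q$ to a transcendental number in $(0,1)$. We may then extend scalars to $\RR$ or $\CC$.

\subsection{Crystal pseudobases and polarizations}

Let $\mcA \subseteq \QQ(q)$ be the local ring at $q = 0$. If $v \in \ker e_i$ has weight $\nu$ and $0 \leq k \leq \inner{h_i}{\nu}$, the Kashiwara operators $\te_i$ and $\tf_i$ send $f_i^{(k)} v$ to $f_i^{(k-1)} v$ and $f_i^{(k+1)} v$, where $f_i^{(-1)} = 0$. A \defn{crystal lattice} of a module is a full $\mcA$-lattice $L$ that is graded by weight and stable under all $\te_i$ and $\tf_i$. A \defn{crystal pseudobase} is a pair $(L, B)$ such that
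\begin{enumerate}
\item $L$ is a crystal lattice;
\item $B = B' \sqcup (-B')$ for a basis $B'$ of $L/qL$ consisting of weight vectors;
\item $B \sqcup \{0\}$ is stable under all $\te_i$ and $\tf_i$; and
\item for $b, b' \in B$, the equalities $\tf_i b = b'$ and $\te_i b' = b$ are equivalent.
\end{enumerate}
Its crystal is $B / \{\pm 1\}$. A \defn{crystal base} is defined in the same way with $B = B'$. The \defn{tensor product rule}~\cite[Thm.~1]{K91} says that a tensor product of crystal bases is a crystal base, and that each Kashiwara operator acts on $b \otimes b'$ by acting on one of the two factors. We only need it for $U_q(\mathfrak{sl}_2)$.

A bilinear pairing of two modules is \defn{admissible} if $(Xv, w) = (v, \psi(X) w)$ for all $X \in U$. Distinct weight spaces are then orthogonal. A tensor product of admissible pairings is admissible, and an admissible pairing of $M$ with $N$ is also one of $M_a$ with $N_{a^{-1}}$. A \defn{prepolarization} is a symmetric admissible form on a module, and we write $\norm{v}^2 = (v,v)$. We order $\QQ(q)$ and $\QQ(q^{1/2})$ by calling a function positive if its values are positive for all small $q > 0$. A \defn{polarization} is a prepolarization that is positive definite for this order. Choosing an orthogonal basis shows that this is the same as being positive definite over $\RR$ for all sufficiently small real $q$.

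\subsection{Kirillov--Reshetikhin modules}

Fix $r \in I_0$, and let $V = W(\varpi_r)$ be Kashiwara's fundamental module. For a sequence $\ba = (a_1, \dotsc, a_n)$ of nonzero scalars, put $V(\ba) = V_{a_1} \otimes \dotsb \otimes V_{a_n}$.

\begin{proposition}[{\cite[5.17, 9.2, 9.3]{Kashiwara02}; for (2), see \cite[\S2.3, \S3.2]{OS08}}]
\label{prop:fundamental}
\mbox{}
\begin{enumerate}[\rm (1)]
\item The weights of $V$ lie in $\varpi_r - \sum_{i \in I_0} \ZZ_{\geq 0} \alpha_i$, and $V_{\varpi_r}$ is spanned by one vector $u$.
\item $V$ has a polarization with $\norm{u}^2 = 1$, and $(U_{K_{\ZZ}} u)_{\varpi_r} = K_{\ZZ} u$.
\item If $k_1 \geq \dotsb \geq k_n$ are integers, then $u^{\otimes n}$ generates $V(q^{k_1}, \dotsc, q^{k_n})$.
\item If $a, b \in \QQ(q)^{\times}$ and $a/b \in \mcA$, there is a homomorphism $V(a,b) \to V(b,a)$ fixing $u \otimes u$.
\end{enumerate}
\end{proposition}

The top weight $n\varpi_r$ of $V(\ba)$ has multiplicity one, so it occurs in exactly one composition factor $S(\ba)$. We write $u$ also for $u^{\otimes n}$ and for its image in any subquotient containing the top weight. Note that
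\begin{equation}
\label{eq:concatenate}
S(\ba) \otimes S(\bb) \cong S(\ba, \bb) \quad \text{whenever the left side is simple.}
\end{equation}

For $X \in U$, let $\phi_{\ba}(X) u$ be the component of top weight of $Xu \in V(\ba)$. Then $\phi_{\ba}(X)$ is a Laurent polynomial in $a_1, \dotsc, a_n$, and it is symmetric by~(4). Since $S(\ba)$ is simple, $Yu$ vanishes in $S(\ba)$ exactly when $\phi_{\ba}(UY) = 0$. Hence $S(\ba)$ does not depend on the order of the $a_j$, and its formation commutes with extension of scalars.

By~(2), there is an admissible pairing of $V(\ba)$ with $V(\ba^{-1})$ such that $(u,u) = 1$, where $\ba^{-1} = (a_1^{-1}, \dotsc, a_n^{-1})$. Thus $\phi_{\ba} = \phi_{\ba^{-1}} \circ \psi$. If $\ba^{-1}$ is a permutation of $\ba$, it follows that
\begin{equation}
\label{eq:form}
(Xu, Yu) = \phi_{\ba}\bigl( \psi(X) Y \bigr)
\end{equation}
defines a nondegenerate prepolarization on $S(\ba)$. It is the only one with $\norm{u}^2 = 1$, since admissibility forces~\eqref{eq:form}.

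Put $t = q_r$ if $\g$ is untwisted and $t = q$ if $\g$ is twisted. The \defn{KR module} is
\[
W^{r,s} = S(\bt_s), \qquad \bt_s = (t^{s-1}, t^{s-3}, \dotsc, t^{1-s}),
\]
and $W^{r,0}$ is the trivial module. This agrees with the fusion construction used in~\cite{BS20}, which produces a simple quotient of $V(\bt_s)$ containing the top weight. We always give $W^{r,s}$ the form~\eqref{eq:form}. Since $U_{K_{\ZZ}}$ is stable under $\Delta$ and $\psi$, part~(2) also gives
\begin{equation}
\label{eq:integral}
(U_{K_{\ZZ}} u, U_{K_{\ZZ}} u) \subseteq K_{\ZZ} \quad \text{in } W^{r,s}.
\end{equation}

\subsection{\texorpdfstring{$q$}{q}-characters}

Let $q$ be real, and work over $\CC$. The $q$-character $\chi_q$ is a ring homomorphism from the Grothendieck ring to a ring of Laurent polynomials in variables $Y_{i,b}$, with $b \in \CC^{\times}$; see~\cite{FR99}, and~\cite{Hernandez10} for the twisted types. The $q$-character of a module has nonnegative coefficients. That of a simple module contains a \defn{dominant} monomial (one with no negative exponent), namely its highest monomial.

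The highest monomial of $V_a$ is a single variable, which we call $y_a$. The \defn{size} of a variable is the modulus of its spectral parameter, normalized so that $y_a$ has size $|a|$.\footnote{Explicitly, $Y_{i,b}$ has size $C|b|^{1/m_i}$ for one constant $C > 0$. Here $m_i = 1$ in untwisted types, $m_i = 2$ in type $A_{2n}^{(2)}$, and $m_i = d_i$ in the other twisted types. In type $A_{2n}^{(2)}$, the affine node of~\cite{Hernandez10} is at the other end of the diagram. This only relabels the fundamental and KR modules, since $S(\ba)$ contains the whole $\Weyl$-orbit of the top weight.}
A monomial other than $1$ is \defn{right-negative} if all of its variables of smallest size have negative exponents (compare~\cite{FM01}). Right-negative monomials are not dominant, and they are closed under products. Let $A_{i,b}$ be the usual monomials lifting the simple roots. By its defining formula, $A_{i,b}$ has a unique variable of smallest size, with exponent $1$. So $A_{i,b}^{-1}$ is right-negative.

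\begin{proposition}[{\cite{Nakajima03}, \cite[Lemma~4.4]{Hernandez06}, \cite[\S4]{Hernandez10}}]
\label{prop:qchar}
For $s \geq 1$ and $a \in \CC^{\times}$, we have
\[
\chi_q(W^{r,s}_a) \in y_{at^{1-s}} \, y_{at^{3-s}} \dotsm y_{at^{s-1}} \bigl( 1 + A^{-1} \, \ZZ[A_{i,b}^{-1}]_{i,b} \bigr),
\]
where $A$ is the monomial $A_{i,b}$ whose variable of smallest size is $y_{at^{s+1}}$.
\end{proposition}

\section{Existence of KR crystals}
\label{sec:existence}

\begin{theorem}
\label{thm:existence}
Let $\g$ be of any affine type, $r \in I_0$, and $s \in \ZZ_{>0}$. Then $W^{r,s}$ has a crystal pseudobase $(L,B)$. In particular, the KR crystal $B^{r,s} = B/\{\pm 1\}$ exists.
\end{theorem}

The lattice will be $L = \{v \mid \norm{v}^2 \in \mcA\}$, and $B$ will be generated from $\pm u$ by the Kashiwara operators. The two points to establish are that
\begin{enumerate}[(i)]
\item the form on $W^{r,s}$ is a polarization (Proposition~\ref{prop:positive}), and
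\item $B$ spans $L/qL$ (Proposition~\ref{prop:span}).
\end{enumerate}
Both rest on the following lemma. Its second part is known from the $T$-system~\cite{Nakajima03,Hernandez06}, and we include a short proof.

\begin{lemma}
\label{lemma:simple}
Let $q$ be real and $m, n, s \geq 1$. The following modules are simple over $\CC$:
\begin{enumerate}[\rm (1)]
\item $W^{r,m}_a \otimes W^{r,n}_b$, for $a, b \in \CC^{\times}$ with $t^2 < |at^m| / |bt^n| < t^{-2}$;
\item $W^{r,s+1} \otimes W^{r,s-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be the product of the two highest monomials, and let $A$ and $A'$ be given by Proposition~\ref{prop:qchar} for the two factors. Every variable of $p$ has size at least $\min(|a|t^{m-1}, |b|t^{n-1})$. By hypothesis, this exceeds both $|a|t^{m+1}$ and $|b|t^{n+1}$, so $p/A$ and $p/A'$ are right-negative. Apart from one copy of $p$, every monomial in the $q$-character of the tensor product is one of these two times a product of $A_{i,c}^{-1}$, and so is right-negative. Thus there is only one dominant monomial, counted with multiplicity, and hence only one composition factor.

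(2) We may assume $s \geq 2$. By~(1), the module $N = W^{r,s}_{t^{-1}} \otimes W^{r,s-1}$ is simple. So $N \cong S(\bb)$ for a sequence $\bb$ of powers of $t$ whose exponents are weakly decreasing and at most $s-2$. Proposition~\ref{prop:fundamental}(3) shows that $N$ is a quotient of $V(\bb)$. It also shows that $u$ generates the quotient $V_{t^s} \otimes W^{r,s}_{t^{-1}}$ of $V(\bt_{s+1})$, which therefore maps onto $W^{r,s+1}$. We obtain surjections
\[
V(t^s, \bb) \twoheadrightarrow V_{t^s} \otimes W^{r,s}_{t^{-1}} \otimes W^{r,s-1} \twoheadrightarrow W^{r,s+1} \otimes W^{r,s-1}.
\]
The first module is generated by $u$, again by Proposition~\ref{prop:fundamental}(3), and hence so is the last. A proper submodule of the last module therefore misses the top weight. For the product form it is orthogonal to $u$, and hence to $Uu$. That form is nondegenerate, so the submodule is zero.
\end{proof}

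\subsection{Positivity}

\begin{proposition}
\label{prop:positive}
The form on $W^{r,s}$ is a polarization.
\end{proposition}

\begin{proof}
Let $q$ be real and small enough that the form on $W^{r,1} = V$ is positive definite, and work over $\RR$. It suffices to show that if $W^{r,s}$ is positive definite for this $q$, then so is $W^{r,s+1}$.

For $x \in [t, 1]$, the sequence $\ba(x) = (x\bt_s, x^{-1}\bt_s)$ is a permutation of its inverse. So
\[
F_x(X,Y) = \phi_{\ba(x)}\bigl( \psi(X) Y \bigr)
\]
is a symmetric bilinear form on $U \otimes_{\QQ(q)} \RR$ whose values are continuous in $x$. It is the pullback of the nondegenerate form~\eqref{eq:form} on $S(\ba(x))$. Since $\ba(t)$ is a permutation of $(\bt_{s+1}, \bt_{s-1})$, Lemma~\ref{lemma:simple} and~\eqref{eq:concatenate} give
\[
S(\ba(x)) \cong
\begin{cases}
W^{r,s}_x \otimes W^{r,s}_{x^{-1}} & \text{if } t < x \leq 1, \\
W^{r,s+1} \otimes W^{r,s-1} & \text{if } x = t.
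\end{cases}
\]
At $x = 1$ and at $x = t$, the form~\eqref{eq:form} is the product form, by uniqueness.

The positive and negative indices of inertia of $F_x$ are lower semicontinuous in $x$, because definiteness on a fixed finite-dimensional subspace is an open condition. On $(t,1]$ their sum is the constant $(\dim W^{r,s})^2$, so both are constant there. Now $F_1$ is positive semidefinite by assumption. Hence so is $F_x$ for $t < x \leq 1$, and so is $F_t$ by continuity. The product form on $W^{r,s+1} \otimes W^{r,s-1}$ is thus positive semidefinite and nondegenerate, so it is positive definite. Its restriction to $W^{r,s+1} \otimes u$ is the form on $W^{r,s+1}$.
\end{proof}

\subsection{The crystal generated by the highest weight vector}

We do not yet know that each $\norm{v}^2$ has even order at $q = 0$, so we adjoin $q^{1/2}$ for the time being. Let $W = \QQ(q^{1/2}) \otimes_{\QQ(q)} W^{r,s}$, let $\mcA' \subseteq \QQ(q^{1/2})$ be the local ring at $0$, and put
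\[
L' = \{ v \in W \mid \norm{v}^2 \in \mcA' \}, \qquad \oL = L' / q^{1/2} L'.
\]
Leading terms of positive elements cannot cancel, so
\begin{equation}
\label{eq:no_cancel}
\text{a sum of nonnegative elements lies in $\mcA'$ only if each of them does.}
\end{equation}
Take an orthogonal basis of weight vectors of $W$, and rescale it by powers of $q^{1/2}$ so that the squared norms are units of $\mcA'$. By Proposition~\ref{prop:positive} and~\eqref{eq:no_cancel}, it is an $\mcA'$-basis of $L'$. Hence $\oL$ is a weight-graded $\QQ$-vector space with a positive definite form. For the same reason,
\begin{equation}
\label{eq:tensor_lattice}
L' \otimes L' = \{ v \in W \otimes W \mid \norm{v}^2 \in \mcA' \}.
\end{equation}

Fix $i \in I$. The space $W$ is the orthogonal sum of the subspaces $f_i^{(k)} (W_{\nu} \cap \ker e_i)$ with $0 \leq k \leq n = \inner{h_i}{\nu}$. For $v, w \in W_{\nu} \cap \ker e_i$, admissibility gives
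\[
(f_i^{(k)} v, f_i^{(k)} w) = q_i^{k(n-k)} \qbinom{n}{k}{q_i} (v,w),
\qquad\text{where}\qquad
q_i^{k(n-k)} \qbinom{n}{k}{q_i} \in 1 + q\mcA.
\]
By~\eqref{eq:no_cancel}, we get $L' = \bigoplus_{\nu,k} f_i^{(k)} (L'_{\nu} \cap \ker e_i)$. So $\te_i$ and $\tf_i$ preserve $L'$. On $\oL$, they are adjoint to each other and do not increase norms.

Let $B \subseteq \oL$ be the set of nonzero vectors obtained from $\pm u$ by applying Kashiwara operators.

\begin{lemma}
\label{lemma:orthonormal}
We have $B = B' \sqcup (-B')$ for an orthonormal set $B'$ of weight vectors. For $b, b' \in B$, the equalities $\tf_i b = b'$ and $\te_i b' = b$ are equivalent.
\end{lemma}

\begin{proof}
Let $v = \sum_{k=0}^m f_i^{(k)} v_k$ be the $i$-string decomposition of a weight vector of $U_{K_{\ZZ}} u$. Then $e_i^{(m)} v$ is $v_m$ times a $q_i$-binomial coefficient, which is a unit of $K_{\ZZ}$. By descending induction, every $v_k$ lies in $U_{K_{\ZZ}} u$. So the Kashiwara operators preserve $U_{K_{\ZZ}} u$, and~\eqref{eq:integral} shows that $(b,b') \in \ZZ$ for all $b, b' \in B$.

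As $0 < \norm{b}^2 \leq \norm{u}^2 = 1$, each $b \in B$ is a unit vector. Two unit vectors with an integer inner product are orthogonal or equal up to sign. Finally, each of the two equalities is equivalent to $(\tf_i b, b') = (b, \te_i b') = 1$.
\end{proof}

\subsection{The derivative of the \texorpdfstring{$R$}{R}-matrix}

Let $D$ be the operator on $W \otimes W$ that acts on $W_{\mu} \otimes W_{\nu}$ by the integer $\inner{h_0}{\mu - \nu}$.

\begin{lemma}
\label{lemma:energy}
There is a weight-preserving operator $H$ on $W \otimes W$ such that
\begin{enumerate}[\rm (1)]
\item $H$ commutes with $e_i$ and $f_i$ for $i \in I_0$, and $2H + D$ commutes with $e_0$ and $f_0$;
\item $H$ preserves $L' \otimes L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be an indeterminate. The modules $W^{r,s}_z \otimes W^{r,s}$ and $W^{r,s} \otimes W^{r,s}_z$ are simple over $\QQ(q,z)$: embed this field in $\RR$ with $t^2 < z < 1$ and use Lemma~\ref{lemma:simple}(1). By~\eqref{eq:concatenate}, there is an isomorphism
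\[
R(z) \colon W^{r,s}_z \otimes W^{r,s} \to W^{r,s} \otimes W^{r,s}_z
\]
fixing $u \otimes u$. Write $R(z) = T(z)/g(z)$, where $g(z) = \sum_n g_n z^n \in \QQ(q)[z]$ is the least common denominator of its entries and $T(z) = \sum_n T_n z^n$. We scale $g$ so that it lies in $\mcA[z]$ and is nonzero modulo $q$.

We claim that $g(1)$ is a unit of $\mcA$. Let $q$ be real, and let $c \in \CC$ satisfy $t^2 < |c| < t^{-2}$. If $g(c) = 0$, then $T(c)$ is a nonzero homomorphism that kills $u \otimes u$. This is impossible because $W^{r,s}_c \otimes W^{r,s}$ is simple. So for all small real $q$, the polynomial $g$ has no zero in the disc $|z - 1| < 1/2$. By Hurwitz's theorem, neither does its nonzero limit as $q \to 0$. This proves the claim.

In particular, $R(z)$ is regular at $z = 1$. We have $R(1) = \id$, since $u \otimes u$ generates $W^{r,s} \otimes W^{r,s}$. Define
\[
H = R'(1) = \frac{T'(1) - g'(1)\id}{g(1)}.
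\]

(1) The action of $U_q(\g_0)$ does not involve $z$, so it commutes with $H$. Put $E_1 = e_0 \otimes K_0^{-1}$ and $E_2 = 1 \otimes e_0$. Differentiating $R(z)(zE_1 + E_2) = (E_1 + zE_2)R(z)$ at $z = 1$ gives $[H, E_1 + E_2] = E_2 - E_1$. On the other hand, $[D, E_1 + E_2] = 2E_1 - 2E_2$. So $2H + D$ commutes with $e_0$. The computation for $f_0$ is the same, with both signs reversed.

(2) The pairings $(v,w)$ and $\bigl( R(z) v, R(z^{-1}) w \bigr)$ of $W^{r,s}_z \otimes W^{r,s}$ with $W^{r,s}_{z^{-1}} \otimes W^{r,s}$ are both admissible. They agree when $v$ is the generator $u \otimes u$, so they are equal. Clearing denominators and taking the constant term in $z$, we find
\[
\sum_n \norm{T_n v}^2 = \Bigl( \sum_n g_n^2 \Bigr) \norm{v}^2 \qquad \text{for all } v \in W \otimes W.
\]
By~\eqref{eq:no_cancel} and~\eqref{eq:tensor_lattice}, each $T_n$ preserves $L' \otimes L'$. Since $g(1)$ is a unit, so does $H$.
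\end{proof}

\subsection{Spanning}

\begin{proposition}
\label{prop:span}
The set $B$ spans $\oL$.
\end{proposition}

\begin{proof}
Let $M$ be the span of $B$, and let $N$ be its orthogonal complement, so that $\oL = M \oplus N$. Both summands are graded by weight. Both are stable under the Kashiwara operators, since $\te_i$ and $\tf_i$ are adjoint. In particular, their characters $\chi_M = \sum_{\nu} (\dim M_{\nu}) e^{\nu}$ and $\chi_N$ are $\Weyl$-invariant.

Fix $i \in I$, and choose bases of $M$ and $N$ made of $i$-strings of weight vectors. Their union is a crystal base of $W$ for the $i$-th copy of $U_q(\mathfrak{sl}_2)$. By the tensor product rule, $\te_i$ and $\tf_i$ preserve each summand of
\[
\oL \otimes \oL = (M \otimes M) \oplus (M \otimes N) \oplus (N \otimes M) \oplus (N \otimes N).
\]
So they commute with the projection $\pi$ onto $M \otimes N$. For a weight-preserving operator $X$ on $\oL \otimes \oL$, put
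\[
\tau(X) = \sum_{\nu} \tr\bigl( \pi X \big|_{(\oL \otimes \oL)_{\nu}} \bigr) e^{\nu}.
\]
When $n = \inner{h_i}{\nu} \geq 0$, the map $\tf_i^{\,n}$ is a bijection between the weight spaces of weights $\nu$ and $\sigma_i \nu$. Hence $\tau(X)$ is $\sigma_i$-invariant whenever $X$ commutes with $\tf_i$.

By Lemma~\ref{lemma:energy}, the operator $H$ acts on $\oL \otimes \oL$, and $\tau(H)$ is $\Weyl$-invariant. It is therefore $\sigma_0$-invariant. The same lemma shows that $\tau(2H + D)$ is $\sigma_0$-invariant, and hence so is $\tau(D)$. Now let $\partial_h e^{\nu} = \inner{h}{\nu} e^{\nu}$, for $h$ a linear form on level-zero weights. Then
\[
\tau(D) = (\partial_{h_0} \chi_M) \chi_N - \chi_M (\partial_{h_0} \chi_N).
\]
This changes sign under $\sigma_0$, because $\sigma_0$ fixes $\chi_M$ and $\chi_N$ and negates $h_0$. So $\tau(D) = 0$. In other words,
\begin{equation}
\label{eq:wronskian}
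(\partial_h \chi_M) \chi_N = \chi_M (\partial_h \chi_N)
\end{equation}
holds for $h = h_0$. It then holds for all $h$, because $\chi_M$ and $\chi_N$ are $\Weyl$-invariant and the $\Weyl$-orbit of $h_0$ spans the space of linear forms.

Take $h$ with $\inner{h}{\alpha_i} = 1$ for all $i \in I_0$. Among the weights of $W$, it attains its maximum only at $\lambda = s\varpi_r$, and $\oL_{\lambda} = \QQ u \subseteq M$. Suppose $N \neq 0$, and let $\mu$ be a weight of $N$ with $\inner{h}{\mu}$ maximal. Comparing the coefficients of $e^{\lambda + \mu}$ in~\eqref{eq:wronskian} gives $\inner{h}{\lambda} \dim N_{\mu} = \inner{h}{\mu} \dim N_{\mu}$. This is a contradiction, since $\mu \neq \lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
By Lemma~\ref{lemma:orthonormal} and Proposition~\ref{prop:span}, the set $B'$ is a basis of $\oL$. Each of its elements lifts to a weight vector of $W^{r,s}$, namely a product of Kashiwara operators applied to $\pm u$. By Nakayama's lemma, these lifts form an $\mcA'$-basis of $L'$. They are therefore a $\QQ(q)$-basis of $W^{r,s}$. As $\mcA' \cap \QQ(q) = \mcA$, they are also an $\mcA$-basis of $L = L' \cap W^{r,s}$. Thus $L$ is a crystal lattice of $W^{r,s}$ with $L/qL = \oL$. The set $B \sqcup \{0\}$ is stable under the Kashiwara operators by construction, and Lemma~\ref{lemma:orthonormal} gives the remaining axiom. Hence $(L,B)$ is a crystal pseudobase.
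\end{proof}

\begin{thebibliography}{KKM{\etalchar{+}}92b}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[Bad14]{Badulescu14}
A.~I. Badulescu, \emph{On $p$-adic Speh representations}, Bull. Soc. Math. France \textbf{142} (2014), 255--267.

\bibitem[BS20]{BS20}
R.~Biswal and T.~Scrimshaw, \emph{Existence of Kirillov--Reshetikhin crystals for multiplicity-free nodes}, Publ. Res. Inst. Math. Sci. \textbf{56} (2020), 761--778.

\bibitem[FM01]{FM01}
E.~Frenkel and E.~Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001), 23--57.

\bibitem[FR99]{FR99}
E.~Frenkel and N.~Reshetikhin, \emph{The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal{W}$-algebras}, Contemp. Math. \textbf{248} (1999), 163--205.

\bibitem[HKO+99]{HKOTY99}
G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi, and Y.~Yamada, \emph{Remarks on fermionic formula}, Contemp. Math. \textbf{248} (1999), 243--291.

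\bibitem[HKO+02]{HKOTT02}
G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi, and Z.~Tsuboi, \emph{Paths, crystals and fermionic formulae}, MathPhys Odyssey 2001, Birkh\"auser, 2002, 205--272.

\bibitem[Her06]{Hernandez06}
D.~Hernandez, \emph{The Kirillov--Reshetikhin conjecture and solutions of $T$-systems}, J. Reine Angew. Math. \textbf{596} (2006), 63--87.

\bibitem[Her10]{Hernandez10}
D.~Hernandez, \emph{Kirillov--Reshetikhin conjecture: the general case}, Int. Math. Res. Not. (2010), 149--193.

\bibitem[JS26]{JS26}
I.-S. Jang and T.~Scrimshaw, \emph{Special Kirillov--Reshetikhin crystals}, preprint, arXiv:2608.27949.

\bibitem[Kac90]{Kac90}
V.~G. Kac, \emph{Infinite-dimensional Lie algebras}, third ed., Cambridge University Press, 1990.

\bibitem[Kas91]{K91}
M.~Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. \textbf{63} (1991), 465--516.

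\bibitem[Kas02]{Kashiwara02}
M.~Kashiwara, \emph{On level-zero representations of quantized affine algebras}, Duke Math. J. \textbf{112} (2002), 117--175.

\bibitem[KKM+92a]{KKMMNN92a}
S.-J. Kang, M.~Kashiwara, K.~C. Misra, T.~Miwa, T.~Nakashima, and A.~Nakayashiki, \emph{Affine crystals and vertex models}, Internat. J. Modern Phys. A \textbf{7}, Suppl.~1A (1992), 449--484.

\bibitem[KKM+92b]{KKMMNN92}
S.-J. Kang, M.~Kashiwara, K.~C. Misra, T.~Miwa, T.~Nakashima, and A.~Nakayashiki, \emph{Perfect crystals of quantum affine Lie algebras}, Duke Math. J. \textbf{68} (1992), 499--607.

\bibitem[Nak03]{Nakajima03}
H.~Nakajima, \emph{$t$-analogs of $q$-characters of Kirillov--Reshetikhin modules of quantum affine algebras}, Represent. Theory \textbf{7} (2003), 259--274.

\bibitem[Nao18]{Naoi18}
K.~Naoi, \emph{Existence of Kirillov--Reshetikhin crystals of type $G_2^{(1)}$ and $D_4^{(3)}$}, J. Algebra \textbf{512} (2018), 47--65.

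\bibitem[NS21]{NS21}
K.~Naoi and T.~Scrimshaw, \emph{Existence of Kirillov--Reshetikhin crystals for near adjoint nodes in exceptional types}, J. Pure Appl. Algebra \textbf{225} (2021), 106593.

\bibitem[Oka07]{Okado07}
M.~Okado, \emph{Existence of crystal bases for Kirillov--Reshetikhin modules of type $D$}, Publ. Res. Inst. Math. Sci. \textbf{43} (2007), 977--1004.

\bibitem[OS08]{OS08}
M.~Okado and A.~Schilling, \emph{Existence of Kirillov--Reshetikhin crystals for nonexceptional types}, Represent. Theory \textbf{12} (2008), 186--207; erratum, 499--500.

\bibitem[Tad86]{Tadic86}
M.~Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 335--382.

\end{thebibliography}
\end{document}
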